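# Instantons, Confinement and Mass Gap for the Two-Dimensional Abelian Higgs Measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** The two-dimensional Abelian Higgs model is the standard example of a gauge theory whose long-distance behaviour is decided by instantons. Callan, Dashen and Gross (1977) predicted that a dilute gas of vortices confines fractional charges, although the Higgs mechanism makes every field massive. We prove this picture for the renormalised model in infinite volume, for every Higgs self-coupling and all small $\hbar$, uniformly in the lattice spacing. Every $\theta$-vacuum has a mass gap, which is asymptotically at least the classical one. The vacuum energy equals $\chi(1-\cos\theta)$ up to an exponentially small relative error, and $-\hbar\log\chi$ converges to the action of one vortex. The string tension of a charge $q$ is exactly the vacuum energy at $\theta=2\pi q$. The proof transfers semi-classical estimates from tori of fixed size to the plane and uses no cluster expansion.

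*Key words and phrases.* Euclidean Quantum Field Theory, Abelian Higgs Model, Large Deviations, Instantons, Confinement, Mass Gap

*2020 Mathematics Subject Classification.* Primary: 81T08, Secondary: 60F10, 81T13, 81T25

## 1 Introduction

The Abelian Higgs model describes a gauge field $A:\mathbb R^2\to\mathbb R^2$ coupled to a charged scalar $\phi:\mathbb R^2\to\mathbb C$. Formally, its Euclidean measure has density $e^{-\mathscr S/\hbar}$, where
$$
\mathscr S(A,\phi)=\frac12\int\Big(F^2+|\nabla_A\phi|^2+\frac\lambda4(|\phi|^2-1)^2\Big),\qquad F=\operatorname{curl}A,\quad \nabla_A=\nabla-iA, \tag{1.1}
$$
and $\lambda>0$. Expanding about a minimiser gives a photon of mass $1$ and a scalar of mass $\sqrt\lambda$, which suggests that all external charges are screened. However, $\mathscr S$ also has vortices, which are localised critical points with flux $\pm2\pi$. Callan, Dashen and Gross [CDG77] argued that these occur with exponentially small density and produce a linear potential between fractional charges. Coleman's lectures [Col85, Ch. 7] made this the textbook instanton calculation in field theory. The purpose of this article is to prove its conclusions.

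**Constructions of the Measure.** Brydges, Fröhlich and Seiler [BFS79, BFS81] constructed the model on $\mathbb R^2$ and verified the Osterwalder–Schrader axioms except for clustering; see also King [Kin86]. On the torus, Bringmann and Cao [BC24] treated it by stochastic quantisation, an approach since extended to non-Abelian groups [BCHZ26]. Barashkov, Chandra, Chevyrev, Koller and Mohamed [BCCKM26] gave a variational construction.

### 1.1 Main Result and Discussion

We use the Villain regularisation. Let $1/a$ be an even integer and let $\Lambda_{l,k}=a\mathbb Z^2/(l\mathbb Z\times k\mathbb Z)$ for $l,k\in\mathbb N$. A configuration consists of $\phi(x)\in\mathbb C$ on sites, $U_j(x)\in U(1)$ on edges $(x,x+ae_j)$, and $F(p)\in\mathbb R$ on plaquettes, subject to $e^{ia^2F(p)}=U(\partial p)$. We integrate these against Lebesgue, Haar and counting measure, respectively. With $\int=a^2\sum$ and $\nabla_{U,j}\phi(x)=a^{-1}(\overline{U_j(x)}\phi(x+ae_j)-\phi(x))$, the renormalised action is
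$$
\mathscr S_a=\frac12\int\Big(F^2+|\nabla_U\phi|^2+\frac\lambda4(|\phi|^2-1)^2-(2\lambda+1)\hbar c_a|\phi|^2\Big),\qquad c_a=\frac1{2\pi}\log\frac1a .
$$
The flux through a region $D$ is $\Phi(D)=\int_DF$, and the topological charge is the integer $Q=\Phi(\Lambda_{l,k})/2\pi$. Let $Z_\theta(l,k)$ be the integral of $e^{i\theta Q-\mathscr S_a/\hbar}$. It equals $\operatorname{tr}\mathsf T_{\theta,k}^{\,l}$ for a positive transfer operator $\mathsf T_{\theta,k}$, described in Section 1.2. We write $\mu_{l,k}$ for the Gibbs probability measure at $\theta=0$, and $\mu_L=\mu_{L,L}$. Limits $L\to\infty$ are taken along *dyadic* integers, meaning powers of two.

A continuum pair $(A,\phi)$ on $\mathbb R^2$ is *admissible* if $\phi$ is locally Lipschitz, $A$ is locally bounded, $F\in L^2$, and the integrand of (1.1) has compact support. The $n$-vortex action is
$$
\mathsf S_n=\inf\Big\{\mathscr S(A,\phi):(A,\phi)\text{ admissible},\ \int F=2\pi n\Big\}.
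$$
One has $\mathsf S_1=\pi$ when $\lambda=1$ [JT80]. For general $\lambda$, $\mathsf S_1$ is the action of the symmetric vortex [Mur26]. Neither fact is needed in the proofs.

**Theorem 1.1.** *Let $\lambda>0$ and $0<\delta<\min(1,\sqrt\lambda)$, and set $m=\min(1,\sqrt\lambda)-\delta$. There exist $\hbar_0,c,L_0>0$ such that the following holds whenever $0<a\le\hbar\le\hbar_0$.*

*(i) (Higgs mechanism.) For all $\theta\in\mathbb R$ and all dyadic $L\ge L_0$, the largest eigenvalue of $\mathsf T_{\theta,L}$ is simple, and every other eigenvalue is at most $e^{-m}$ times the largest. The measures $\mu_L$ converge locally in total variation to a measure $\mu$. If the supports of two bounded local observables are separated by an axis-parallel strip of integer width $t$, then*
$$
|\operatorname{Cov}_\mu(O_1,O_2)|\le e^{-mt}\,\|O_1\|_{L^2(\mu)}\|O_2\|_{L^2(\mu)} .
$$

*(ii) (Dilute instanton gas.) The vacuum energy $\mathcal E(\theta)=-\lim_{L\to\infty}L^{-2}\log\mu_L(e^{i\theta Q})$ exists and is smooth in $\theta$. With $\chi=\mathcal E''(0)$, one has, for all $\theta$,*
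$$
|\hbar\log\chi+\mathsf S_1|\le\delta,\qquad |\mathcal E(\theta)-\chi(1-\cos\theta)|\le e^{-c/\hbar}\chi(1-\cos\theta).
$$

*(iii) (Confinement and screening.) For $|q|\le1/\delta$ and every axis-parallel rectangle $D$ with integer corners,*
$$
e^{-\mathcal E(2\pi q)|D|-\delta|\partial D|}\le\mu\big(e^{iq\Phi(D)}\big)\le e^{-\mathcal E(2\pi q)|D|}.
$$

Thus non-integer charges obey an area law with string tension $(1-\cos2\pi q)\,e^{-(\mathsf S_1+o(1))/\hbar}$, while integer charges obey a perimeter law.

No constant depends on $a$. By (1.3) below, the laws of $F$ are tight as $a\to0$ at fixed $\hbar$. The bounds in (ii) and (iii), and the decay of flux correlations, therefore pass to every continuum limit point. We do not address the uniqueness of that limit.

**Intuition and Semi-Classical Physics.** Suppose that vortices and antivortices form independent Poisson processes of intensity $\chi/2$. The flux through $D$ then has characteristic function $\exp(-\chi(1-\cos2\pi q)|D|)$, as in the theorem. Indeed, Theorem 2.1 and (ii) show that $Q$ converges in law to the difference of two independent Poisson variables when $\hbar\to0$ and $\chi L^2$ converges to a positive number. The effect is invisible at every order of perturbation theory. It becomes significant only at distances of order $e^{\mathsf S_1/2\hbar}$.

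**Large Deviations and Earlier Work on the Higgs Regime.** Klose and Mayorcas [KM24] derive a large deviation principle (LDP) for the periodic $\Phi^4_3$ measure, and name semi-classical limits of gauge theories as a main motivation and a future direction. In finite volume, such LDPs are known for pure Yang–Mills theory on surfaces [LN06] and for the Abelian Higgs measure on the trivial bundle over the torus [BCCKM26]. The latter is the closest recent result to ours.

At fixed lattice spacing, confinement of fractional charges goes back to [IN79, BFS79], and the Higgs mass gap to [BBIJ84]. A multiscale approach to the gap was developed in [BIJ88]. We are not aware of an earlier proof of the instanton asymptotics, or of the bound in (i), that is uniform in the cut-off.

**Strategy of Proof.** All ultraviolet analysis takes place on tori of fixed size. It yields three inputs: the one-loop asymptotics of the partition function (Proposition 2.2), an LDP upper bound (Proposition 4.2), and the cost of creating a vortex pair without changing the fields on a grid (Proposition 4.3). These are transferred to large volumes in three steps.

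1. The one-loop asymptotics initialise the *purity bootstrap*. This finite-size criterion was introduced in the proof of the Haldane gap [Ope26], and we use it in the form given by Grover [Gro26]. It proves (i) and bounds finite-size errors by $e^{-mL}$.
2. A second bootstrap, for transfer operators containing Wilson lines, proves (iii).
3. For $L\approx\hbar^{-2}$, finite-size errors are much smaller than the weight of a vortex, while vortices are still rare. Reflection positivity reduces an LDP for $Q$ on such a torus to the fixed-size inputs. Together with the classical inequality $\inf_{n\ge2}\mathsf S_n>\mathsf S_1$, this proves (ii).

**Future Directions.** We determine $\chi$ only to exponential order. Its prefactor should be $\hbar^{-1}$ times a renormalised determinant at the vortex. The three-dimensional and non-Abelian models would require new ultraviolet inputs.

**Organisation of this Article.** Sections 2, 3 and 4 prove parts (i), (iii) and (ii), in that order. Appendix A treats the classical action, and Appendix B proves the three fixed-size inputs.

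### 1.2 Notations, Conventions and Preliminaries

**Constants and Limits.** We always assume $a\le\hbar\le1$, and statements about $\hbar\to0$ are uniform in such $a$. The constants $c,C$, and those implicit in $\lesssim$, never depend on $a$ or $\hbar$. For operators, $\|\cdot\|_p$ is the Schatten norm and $\|\cdot\|$ is the operator norm.

**The Dual Representation.** Under Haar measure, the plaquette holonomies are independent and uniform, conditioned to have product one. Up to a constant per plaquette, the pure gauge weight of $F$ is therefore the law of white noise of variance $\hbar$, multiplied by
$$
2\pi\sum_{n\in\mathbb Z}\delta_0\Big(\int F-2\pi n\Big)=\sum_{j\in\mathbb Z}e^{ij\int F}.
$$
Given $F$, the field $U$ is determined up to gauge by two uniform holonomies around the torus.

Expanding the hopping terms shows that the $\phi$-integral is an absolutely convergent Fourier series in $U$ with non-negative coefficients, supported on divergence-free integer currents. Averaging over the two holonomies retains the currents that bound integer-valued plaquette functions $h$. Hence there are weights $w(h)=w(-h)\ge0$ such that, for complex $f$,
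$$
\mu_{l,k}\big(e^{i\int fF}\big)=\frac{\sum_hw(h)\,e^{-\frac\hbar2\int(h+f)^2}}{\sum_hw(h)\,e^{-\frac\hbar2\int h^2}}. \tag{1.2}
$$
For real $f$ it follows that
$$
\mu_{l,k}\big(e^{\int fF}\big)\le e^{\frac\hbar2\int f^2},\qquad \mu_{l,k}\big(e^{i\int fF}\big)\ge e^{-\frac\hbar2\int f^2}. \tag{1.3}
$$
In particular, $Z_\theta>0$ and $\mu_L(|Q|\ge n)\le2e^{-2\pi^2n^2/(\hbar L^2)}$. The same expansion with a quadratic potential gives the *diamagnetic inequality* $\det(1-\Delta_U)\ge\det(1-\Delta)$ of [BFS79].

**Transfer Operators and Reflection Positivity.** Fix the fields on two adjacent vertical lattice circles of length $k$. Integrate the weight over the fields between them, including half of the action on each circle. This gives a Hilbert–Schmidt kernel, which is Hermitian because reflections reverse the sign of $F$. Its power $1/a$ is $\mathsf T_{\theta,k}$, which is therefore positive and trace class. Rotation invariance gives $Z_\theta(l,k)=Z_\theta(k,l)$.

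By the Markov property, $\mu_{l,k}$ is reflection positive across lattice lines. Tile the torus by closed square *blocks* of side $R$, where $l/R,k/R\ge2$ are dyadic. For a bounded function $f$ of the fields in one block, let $f^\sharp$ be the product of its images in all blocks under successive reflections, each accompanied by complex conjugation. The *chessboard estimate* [FILS78] states that, for $f_i$ living in distinct blocks,
$$
\Big|\mu_{l,k}\Big(\prod_if_i\Big)\Big|\le\prod_i\mu_{l,k}(f_i^\sharp)^{R^2/(lk)} . \tag{1.4}
$$
We use the same notation for events. For a union $D$ of unit squares, (1.4) gives the classical bound
$$
\mu_{l,k}\big(e^{iq\Phi(D)}\big)\le\mu_{l,k}\big(e^{2\pi iqQ}\big)^{|D|/(lk)}. \tag{1.5}
$$

**Impurity.** For a trace class operator $X\ge0$ with eigenvalues $x_i$, set $\iota(X)=(\operatorname{tr}X)^2-\operatorname{tr}X^2=2\sum_{i<j}x_ix_j$. Then
$$
\iota(X^2)\le\tfrac12\iota(X)^2,\qquad \|X^2-(\operatorname{tr}X)X\|_1=\iota(X). \tag{1.6}
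$$

## 2 Mass Gap and Thermodynamic Limit

Theorem 1.1 (i) will follow from the next result.

**Theorem 2.1.** *There is a dyadic $L_0$ such that the following holds for small $\hbar$ and all $\theta$. The limit $f_\theta=\lim_{L\to\infty}L^{-2}\log Z_\theta(L,L)$ exists. For dyadic $l\ge L_0$, the operator $\mathsf T_{\theta,l}$ has the spectral gap stated in Theorem 1.1 (i), and*
$$
0\le\log Z_\theta(l,l)-l^2f_\theta\le e^{-ml}. \tag{2.1}
$$
*Let $P_{\theta,k}$ be the projection onto the top eigenvector, and set $\hat{\mathsf T}_{\theta,k}=e^{-kf_\theta}\mathsf T_{\theta,k}$. Then, with an absolute constant $C$,*
$$
\|\hat{\mathsf T}_{\theta,k}^{\,j}-P_{\theta,k}\|_1\le Ce^{-ml}\qquad\text{for } j,k\in\{l,2l,4l\}. \tag{2.2}
$$

In particular, $\mathcal E(\theta)=f_0-f_\theta$ exists. The model-specific input is proved in Appendix B.4.

**Proposition 2.2 (One-loop asymptotics).** *There is a number $\mathfrak f(a,\hbar)$ such that, for each fixed $L$, as $\hbar\to0$ and uniformly in $\theta$,*
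$$
\log Z_\theta(L,L)=L^2\mathfrak f(a,\hbar)-\tfrac12\log\det(1-\Delta)-\tfrac12\log\det(\lambda-\Delta)+o(1).
$$
*Here $\Delta$ is the Laplacian on $\Lambda_{L,L}$.*

*Proof of Theorem 2.1.* We suppress $\theta$ and set
$$
u(l,k)=2\log Z(l,k)-\log Z(2l,k)\ge0,\qquad \Upsilon(l)=4\log Z(l,l)-\log Z(2l,2l).
$$

**Step 1: The bootstrap** (following [Ope26, Gro26]). By (1.6), $1-e^{-u(2l,k)}\le\frac12(e^{u(l,k)}-1)^2$. Consequently, $u(2l,k)\le u(l,k)^2$ whenever $u(l,k)\le\frac14$. Doubling the two sides in either order gives
$$
2u(l,k)+u(k,2l)=2u(k,l)+u(l,2k),\qquad \Upsilon(l)=2u(l,l)+u(l,2l).
$$
Suppose that $\Upsilon=\Upsilon(l)\le\frac1{10}$. Then $u(l,l),u(l,2l)\le\Upsilon$ and $u(2l,2l)\le\Upsilon^2$. The first identity with $k=2l$ gives $u(l,4l)\le2\Upsilon+\Upsilon^2\le2.1\Upsilon$. Hence
$$
\Upsilon(2l)=2u(2l,2l)+u(2l,4l)\le7\Upsilon(l)^2. \tag{2.3}
$$

**Step 2: The initial scale.** Let $p^a_t$ be the heat kernel on $a\mathbb Z^2$. By the method of images, $-\log\det(M^2-\Delta)$ is $L^2$ times a number independent of $L$, plus
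$$
L^2\sum_{n\in\mathbb Z^2\setminus0}\int_0^\infty e^{-M^2t}p_t^a(nL)\,\frac{dt}t .
$$
By the local limit theorem and the usual random walk tail bounds, this converges as $a\to0$ to the same expression with the Gaussian kernel, which is $O(L^2e^{-ML})$. Proposition 2.2 therefore gives
$$
\limsup_{\hbar\to0}\ \sup_\theta\Upsilon(L)\le CL^2e^{-\min(1,\sqrt\lambda)L}. \tag{2.4}
$$
Choose $L_0$ large and then $\hbar$ small, so that $7\Upsilon(L_0)\le e^{-mL_0}\le\frac12$. By (2.3), $7\Upsilon(l)\le e^{-ml}$ for all dyadic $l\ge L_0$.

**Step 3: Conclusion.** The limit $f$ exists, and
$$
\log Z(l,l)-l^2f=\sum_{i\ge0}4^{-i-1}\Upsilon(2^il), \tag{2.5}
$$
which proves (2.1). Let $t_0\ge t_1$ be the two largest eigenvalues of $\mathsf T_l$. Then $1+(t_1/t_0)^l\le e^{u(l,l)}\le1+e^{-ml}$, which is the gap.

Step 1 shows that $u(j,k)\le2.1\Upsilon(l)$ for $j,k\in\{l,2l,4l\}$. Starting from (2.1) and doubling at most five times, we find that $X=\hat{\mathsf T}_k^{\,j}$ and $X^2$ both have trace $1+O(e^{-ml})$. The top eigenvalue of $X$ lies between $\operatorname{tr}X^2/\operatorname{tr}X$ and $\operatorname{tr}X$, so (2.2) follows. ∎

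Define the normalised Wilson loop $\hat W_D=e^{iq\Phi(D)+\mathcal E(2\pi q)|D|}$.

**Corollary 2.3.** *Let $L\ge2L_0$ be dyadic. Suppose that $O$ is supported in a square of side $L/2$, and that either $|O|\le1$ or $O=\hat W_D$ for a rectangle $D$ with integer corners. Then $\mu(O)=\lim_{L'\to\infty}\mu_{L'}(O)$ exists, and $|\mu_L(O)-\mu(O)|\le Ce^{-mL/2}$.*

*Proof.* Let $k\in\{L,2L\}$. Let $\hat O$ be the operator obtained by inserting $O$ into the integral defining $\hat{\mathsf T}_{0,k}^{L/2}$. Then $\|\hat O\|_2\le C$. In the first case this follows from pointwise domination of the kernel. In the second, $\|\hat O\|_2^2$ is a normalised partition function on $\Lambda_{L,k}$ containing $D$ and its mirror image, so (1.5) and (2.2) apply.

For $j\in\{L,2L\}$, (2.2) now gives
$$
\mu_{j,k}(O)=\frac{\operatorname{tr}(\hat O\,\hat{\mathsf T}_{0,k}^{\,j-L/2})}{\operatorname{tr}\hat{\mathsf T}_{0,k}^{\,j}}=\operatorname{tr}(\hat OP_{0,k})+O(e^{-mL/2}).
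$$
This compares $\mu_{L,L}$ with $\mu_{2L,L}$. After exchanging the axes, it also compares $\mu_{2L,L}$ with $\mu_{2L,2L}$. Sum over the dyadic scales. ∎

*Proof of Theorem 1.1 (i).* Only the covariance bound remains. On the infinite cylinder of circumference $L$, the fields on successive circles form a stationary reversible Markov chain. Its unit-time transition operator has norm at most $e^{-m}$ on centred functions. Conditioning on the two sides of the strip proves the bound on the cylinder. The last display shows that the cylinder measures also converge to $\mu$. ∎

The next corollary carries estimates from a fixed torus to arbitrarily large ones.

**Corollary 2.4.** *Let $R$ be dyadic and let $\hbar$ be small, depending on $R$. For every dyadic $L\ge2R$ and all events $E_i$ in distinct blocks of side $R$,*
$$
\mu_L\Big(\bigcap_iE_i\Big)\le\prod_iC_R\,\mu_{2R}(E_i^\sharp)^{1/4}.
$$

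*Proof.* Write $Z(l,k;E^\sharp)$ for the partition function at $\theta=0$ restricted to $E^\sharp$. If $M$ is the operator of one column of constrained blocks, then
$$
Z(L,k;E^\sharp)=\operatorname{tr}(MM^*)^{L/2R}\le(\operatorname{tr}MM^*)^{L/2R}=Z(2R,k;E^\sharp)^{L/2R}.
$$
Repeating this in the other direction gives $Z(L,L;E^\sharp)\le Z(2R,2R;E^\sharp)^{(L/2R)^2}$. By (2.4) and (2.5),
$$
L^{-2}\log Z_0(L,L)\ge f_0\ge(2R)^{-2}\big(\log Z_0(2R,2R)-C_R\big).
$$
Now apply (1.4). ∎

## 3 String Tension and Vacuum Energy Coincide

We now prove Theorem 1.1 (iii). Fix $|q|\le1/\delta$ and $\theta=2\pi q$. Write $\hat W(j,k)=\mu(\hat W_D)$ for a $j\times k$ rectangle $D$. The upper bound is immediate from (1.5), so the task is to show that $\hat W$ decays at most like the exponential of the perimeter.

**Lemma 3.1.** *Let $0<\tau\le m/10$. If $l_0$ is a sufficiently large dyadic integer and $\hbar$ is then small, we have $\hat W(l,l)\ge\frac12e^{-2\tau l}$ for all dyadic $l\ge l_0$.*

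*Proof.* Let $\mathsf D_k$ be the unit-time transfer operator on a circle of length $2k$, with the factor $e^{iq\Phi}$ inserted over one half of the circle, multiplied by $e^{-k(f_\theta+f_0)}$. It is positive and trace class, for the same reason as $\mathsf T_{\theta,k}$. Set
$$
s_l=\operatorname{tr}\mathsf D_l^l,\qquad \iota_l=\iota(\mathsf D_l^l),\qquad y_l=\operatorname{tr}\big(\mathsf D_l^l\,\hat{\mathsf T}_{0,2l}^{\,l}\big).
$$
By Corollary 2.3, $\hat W(l,l)=y_l+O(e^{-ml})$.

Exchanging the axes and using (2.2), we have for $j,k\in\{l,2l,4l\}$
$$
\operatorname{tr}\mathsf D_k^j=\operatorname{tr}\big(\hat{\mathsf T}_{\theta,j}^{\,k}\hat{\mathsf T}_{0,j}^{\,k}\big)=\operatorname{tr}(P_{\theta,j}P_{0,j})+O(e^{-ml}).
$$
The main term is at most one and does not depend on $k$. Thus $\mathsf D_{2l}^l$ has trace $s_l+O(e^{-ml})$ and impurity $\iota_l+O(e^{-ml})$. By (1.6),
$$
\iota_{2l}\le\tfrac12\big(\iota_l+Ce^{-ml}\big)^2. \tag{3.1}
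$$

By (1.3), $0\le\mathcal E(\theta)\le\hbar q^2/2$, and $\mu_{j,k}(e^{iq\Phi(D)})\to1$ for each fixed region $D$ as $\hbar\to0$. For small $\hbar$, each of $s_{l_0}$, $\operatorname{tr}\mathsf D_{l_0}^{2l_0}$ and $y_{l_0}$ is therefore $1+O(e^{-ml_0})$. For large $l_0$, induction in (3.1) gives $\iota_l\le e^{-ml/2}$ for all dyadic $l\ge l_0$.

By (1.6), it follows that $\|X^2-s_lX\|_1\le Ce^{-ml/2}$ for both $X=\mathsf D_l^l$ and $X=\mathsf D_{2l}^l$. Up to errors $O(e^{-ml/2})$, we obtain $s_{2l}\approx s_l^2$ and
$$
y_{2l}=\operatorname{tr}\big(\mathsf D_{2l}^{2l}\hat{\mathsf T}_{0,4l}^{2l}\big)\approx s_l\operatorname{tr}\big(\mathsf D_{2l}^{l}\hat{\mathsf T}_{0,4l}^{\,l}\big)=s_l\operatorname{tr}\big(\mathsf D_{l}^{2l}\hat{\mathsf T}_{0,2l}^{2l}\big)\approx s_l^2y_l .
$$
The middle equality is another exchange of the axes. For large $l_0$, the errors are smaller than $e^{-4\tau l}$. The bounds $s_l\ge2e^{-\tau l}$ and $y_l\ge e^{-2\tau l}$ therefore hold at $l_0$ and pass from $l$ to $2l$. ∎

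*Proof of Theorem 1.1 (iii).* By (1.3) and (1.5), $0<\hat W\le1$. Reflection positivity gives $\hat W(j,k)^2\le\hat W(j-1,k)\hat W(j+1,k)$. A bounded log-convex sequence is non-increasing, so $\hat W$ is non-increasing in both variables.

Apply Lemma 3.1 with $\tau=\min(\delta,m)/10$, and with $l_0$ so large that $e^{-\tau l_0}\le\frac12$. If $\max(j,k)\ge l_0$, comparison with the next dyadic square gives $\hat W(j,k)\ge e^{-5\tau\max(j,k)}$. For smaller rectangles, (1.3) gives $\hat W(j,k)\ge e^{-\hbar q^2l_0^2/2}\ge e^{-\delta}$. ∎

## 4 Large Deviations of the Topological Charge

Theorem 1.1 (ii) will follow from an LDP on tori that grow as $\hbar\to0$.

**Theorem 4.1.** *Let $L=L(\hbar)$ be the dyadic integer in $(\hbar^{-2},2\hbar^{-2}]$. For every non-empty $I\subset\mathbb Z$,*
$$
\lim_{\hbar\to0}\hbar\log\mu_L(Q\in I)=-\inf_{n\in I}\mathsf S_n .
$$

### 4.1 The Upper Bound

The field $\phi$ becomes a distribution as $a\to0$, so we locate vortices using covariant averages. A *cell* is an open unit square $\square_z$ centred at $z\in(\mathbb Z+\frac12)^2$. Let $\ell_{z,x}$ be the path from $z$ to $x$ that is first horizontal and then vertical. For adjacent $z,z'$, define
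$$
\phi_z=\int_{\square_z}\overline{U(\ell_{z,x})}\,\phi(x)\,dx,\qquad b_{zz'}=\operatorname{Arg}\big(\overline{\phi_z}\;\overline{U([z,z'])}\,\phi_{z'}\big).
$$
Almost surely, $b_{zz'}$ is well defined and lies in $(-\pi,\pi)$. For $v\in\mathbb Z^2$, let $\square_v$ be the unit square centred at $v$, whose corners are cell centres. Set
$$
n_v=\frac1{2\pi}\Big(\Phi(\square_v)+\sum_{zz'\in\partial\square_v}b_{zz'}\Big).
$$
This is a gauge-invariant integer. It is odd under reflections and depends only on the four cells at $v$. Moreover, $\sum_vn_v=Q$. We call $v$ *charged* if $n_v\ne0$. The same definitions apply to a continuum pair, with $U(\ell)=e^{iA(\ell)}$ and $A(\ell)$ the line integral.

On $\{Q=0\}$ we may choose the Coulomb gauge, in which $U=e^{iaA}$ and $F=\operatorname{curl}A$. The next result is proved in Appendices B.3 and B.4.

**Proposition 4.2 (Approximation by classical fields).** *Fix $l\in\mathbb N$ and $s,\tau>0$. For small $\hbar$, there are an event $\mathcal G\subset\{Q=0\}$ on $\Lambda_{l,l}$ and a random smooth periodic pair $(B,\psi)$ such that:*

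*(a) $\mu_l(\{Q=0\}\setminus\mathcal G)\le e^{-s/\hbar}$;*

*(b) $\mu_l(\mathcal G\cap\{\mathscr S(B,\psi)\ge t\})\le e^{-(t-\tau)/\hbar}$ for all $t\le s$;*

*(c) on $\mathcal G$, one has $|\phi_z-\psi_z|\le\tau$ and $|A([z,z'])-B([z,z'])|\le\tau$ for all adjacent $z,z'$, where $\psi_z$ is computed with $B$.*

*Proof of the upper bound in Theorem 4.1.* Fix $s,\tau>0$.

**Step 1: There are few charged vertices.** Use blocks of side $2$, and let $E$ be the event that the centre of a block is charged. By Lemma A.1 (a) and Proposition 4.2 (c), the event $E\cap\mathcal G$ on $\Lambda_{4,4}$ forces $\mathscr S(B,\psi)\ge c$. Since $\mu_4(Q\ne0)\le2e^{-c/\hbar}$, we obtain $\mu_4(E)\le e^{-c/\hbar}$.

Apply Corollary 2.4 to each of the four parity classes of vertices. Since $L$ is polynomial in $1/\hbar$, a union bound gives a number $k_0=k_0(s)$ such that, outside an event of probability $e^{-s/\hbar}$, at most $k_0$ vertices are charged. By (1.3), we may also assume that $|\Phi(\square_z)|,|\Phi(\square_v)|\le t_0(s)$ for all $z$ and $v$. All $n_v$ are then bounded.

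**Step 2: The cost of a charged block.** Take $r$ from Lemma A.1 (b), applied with $4s$ and $\tau$. Fix a dyadic $R>4(2r+1)k_0$. For a block $\Sigma$ of side $R$, let $E$ be the event that:

- no interior vertex within distance $r$ of $\partial\Sigma$ is charged;
- the charges of the interior vertices sum to a given $n$;
- $\Phi(\Sigma)$ lies in a given interval of length one.

On $\Lambda_{2R,2R}$, the four fluxes in $E^\sharp$ cancel up to an error of at most $2$. Hence $E^\sharp\subset\{Q=0\}$.

Apply Proposition 4.2 with $4s$ and with a tolerance that is at most $\tau$ and small compared with $1/R$. Suppose that $E^\sharp\cap\mathcal G$ holds and that $\mathscr S(B,\psi)\le4s$. Lemma A.1 (b) provides a ring of cells in each block. By (c), the sum of $b_{zz'}+A([z,z'])$ around this ring is the same multiple of $2\pi$ for $(A,\phi)$ and for $(B,\psi)$, namely $\pm2\pi n$. Each block thus carries action at least $\mathsf S_n-\tau$. By (a) and (b),
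$$
C_R\,\mu_{2R}(E^\sharp)^{1/4}\le e^{-(\min(\mathsf S_n,s)-2\tau)/\hbar}. \tag{4.1}
$$

**Step 3: Summation.** On the event of Step 1, some integer translate of the block grid stays at distance more than $r$ from every charged vertex. Then $Q$ is the sum of at most $k_0$ non-zero block charges. There are at most $CL^{2k_0}$ choices for the translate, the blocks, their charges and their flux intervals. Corollary 2.4, (4.1) and the subadditivity of $\mathsf S_n$ give
$$
\limsup_{\hbar\to0}\hbar\log\mu_L(Q\in I)\le-\min\big(\inf_I\mathsf S_n,s\big)+2k_0\tau .
$$
Let $\tau\to0$ and then $s\to\infty$. ∎

### 4.2 The Lower Bound

We need to create a vortex in a block while keeping its rough boundary values fixed. The required estimate is proved in Appendix B.5.

**Proposition 4.3 (Pair creation).** *Let $n\ge1$ and $\tau>0$, and let $R$ be sufficiently large. Let $\Sigma_1,\Sigma_2$ be two of the four blocks of $\Lambda_{2R,2R}$. Consider a sequence $\hbar\to0$ and gauge-invariant events $E$ that depend only on the fields on the block boundaries. If $\liminf\mu_{2R}(E)>0$, then eventually*
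$$
\mu_{2R}\big(E\cap\{|\Phi(\Sigma_1)-2\pi n|<1,\ |\Phi(\Sigma_2)+2\pi n|<1\}\big)\ge e^{-(2\mathsf S_n+\tau)/\hbar}.
$$

*Proof of the lower bound in Theorem 4.1.* The upper bound gives $\mu_L(Q=0)\to1$. By symmetry, it remains to treat $I=\{n\}$ with $n\ge1$. Call the boundary data of a block $\Sigma$ *bad* if the conditional probability of $\big||\Phi(\Sigma)|-2\pi n\big|<1$ is less than $p=e^{-(\mathsf S_n+\tau)/\hbar}$.

Let $E$ be the event that all four blocks of $\Lambda_{2R,2R}$ have bad boundary data. The blocks are conditionally independent, so the probability in Proposition 4.3 is at most $p^2$. That proposition therefore forces $\mu_{2R}(E)\to0$. By Corollary 2.4, the $\mu_L$-probability that a given block $\Sigma$ is bad tends to zero.

By (1.3) and $\mu_L(Q=0)\to1$, we also have $|\Phi(\Sigma^c)|<1$ with probability tending to one. Condition on an exterior configuration that has this property and is not bad. Since $Q$ is an integer, the conditional probability of $|Q|=n$ is at least $p$. Hence $\mu_L(Q=n)\ge p/4$ for small $\hbar$. ∎

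### 4.3 Proof of the Dilute Gas Formula

*Proof of Theorem 1.1 (ii).* For dyadic $l\ge L_0$, let $\mathcal E_l(\theta)=-l^{-2}\log\mu_l(e^{i\theta Q})$. By (2.1), $|\mathcal E_l-\mathcal E|\le e^{-ml}$.

By (1.2), the function
$$
g(q)=\tfrac12\hbar l^2q^2-l^2\mathcal E_l(2\pi q)
$$
is the cumulant generating function of a real random variable $Y$, and $0\le g(q)\le l^2q^2/2$. Under the law tilted by $e^{qY}$ with $|q|\le1$, the mean of $e^{|Y|}$ is thus at most $2e^{2l^2}$. The $k$-th moment, and hence $g^{(k)}(q)$, is $O_k(l^{2k})$. Apply the interpolation inequality $\|f^{(k)}\|_\infty^2\lesssim_k\|f\|_\infty\|f^{(2k)}\|_\infty$ to the periodic functions $\mathcal E_{2l}-\mathcal E_l$ and sum over scales. This shows that $\mathcal E$ is smooth and that $\|\mathcal E-\mathcal E_l\|_{C^2}\le Ce^{-ml/3}$. Both functions are even and vanish at zero, so
$$
|\mathcal E(\theta)-\mathcal E_l(\theta)|\le Ce^{-ml/3}(1-\cos\theta). \tag{4.2}
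$$

Now take $l=L(\hbar)$ and $p_n=\mu_L(Q=n)$. Theorem 4.1 gives $\hbar\log p_1\to-\mathsf S_1$. Together with Proposition A.3, and with (1.3) for $n>L^2$, it also gives $\sum_{n\ge2}n^2p_n\le e^{-c/\hbar}p_1$. Since $1-\cos n\theta\le n^2(1-\cos\theta)$,
$$
\mathcal E_L(\theta)=-L^{-2}\log\Big(1-2\sum_{n\ge1}p_n(1-\cos n\theta)\Big)=\frac{2p_1}{L^2}(1-\cos\theta)\big(1+O(e^{-c/\hbar})\big).
$$
As $L>\hbar^{-2}$, the error in (4.2) can be absorbed, so the same formula holds for $\mathcal E$. Letting $\theta\to0$ gives $\chi=2p_1L^{-2}(1+O(e^{-c/\hbar}))$. Both claims follow after decreasing $c$. ∎

## Appendix A The Classical Action

The infimum $\mathsf S_n$ is unchanged if only smooth admissible pairs are used. Indeed, after a Lipschitz gauge transformation, an admissible pair equals $(n\nabla\arg x,e^{in\arg x})$ outside a disc. Its difference from a fixed smooth pair then has compact support and can be mollified.

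Complex conjugation gives $\mathsf S_{-n}=\mathsf S_n$. Translating two pairs far apart and forming $(A+A',\phi\phi')$ gives $\mathsf S_{n+n'}\le\mathsf S_n+\mathsf S_{n'}$. Finally, the Bogomolny inequalities
$$
\int|\nabla_A\phi|^2\ge\Big|\int F|\phi|^2\Big|,\qquad F^2+\frac\lambda4(1-|\phi|^2)^2\ge\sqrt\lambda\,\big|F(1-|\phi|^2)\big|
$$
give $\mathsf S_n\ge\min(1,\sqrt\lambda)\pi|n|$.

### A.1 Coarse-Grained Degree

**Lemma A.1.** *Let $(B,\psi)$ be smooth.*

*(a) Suppose that its action on a $3\times3$ square of cells is at most a sufficiently small $\kappa$. After a gauge transformation on this square, $\|B\|_{H^1}+\|\psi-1\|_{H^1}\lesssim\sqrt\kappa$. In that gauge, $\psi_z-1$, $b_{zz'}$ and the integrals of $B$ along axis-parallel segments are $O(\sqrt\kappa)$.*

*(b) Given $s,\tau>0$, there is $r$ with the following property. Suppose that the action on $[0,R]^2$ is at most $s$, where $R\ge4r$. Then there is a concentric square ring of cells, within distance $r$ of the boundary, on which $|\psi_z|\ge\frac12$ and $|b_{zz'}|\le1$. Moreover, the action on $[0,R]^2$ is at least $\mathsf S_d-\tau$, where $2\pi d=\sum(b_{zz'}+B([z,z']))$ and the sum runs around the ring.*

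*Proof.* (a) Choose $B$ to be the rotated gradient of the Newtonian potential of the curvature restricted to the square. Then $\|B\|_{H^1}\lesssim\sqrt\kappa$, and
$$
\|\nabla\psi\|_{L^2}\le\|\nabla_B\psi\|_{L^2}+\|B\|_{L^4}\|\psi\|_{L^4}\lesssim\sqrt\kappa .
$$
Poincaré's inequality and a constant phase rotation give the first claim. The rest follows from the trace theorem.

(b) Among the first $r$ rings, there are three consecutive ones with total action at most $\kappa=Cs/r$. The middle ring contains a concentric square contour $\Gamma$ along which the action density integrates to $O(\kappa)$. On $\Gamma$, write $\psi=\rho e^{i\vartheta}$ and $v=\vartheta'-B_{\rm tan}$. Then $\|\rho-1\|_{H^1(\Gamma)}+\|v\|_{L^2(\Gamma)}\lesssim\sqrt\kappa$.

We claim that $\psi$ has winding number $d$ on $\Gamma$. Pick $x_z\in\Gamma\cap\square_z$ and set
$$
\alpha_z=B(\ell_{z,x_z})+\operatorname{Arg}\big(\overline{\psi_z}\,e^{-iB(\ell_{z,x_z})}\psi(x_z)\big).
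$$
For consecutive $z,z'$, the number
$$
\int_{x_z}^{x_{z'}}\vartheta'-(\alpha_{z'}-\alpha_z)-b_{zz'}-B([z,z'])
$$
is gauge invariant and lies in $2\pi\mathbb Z$. In the gauge of (a), $\psi$ is uniformly close to $1$ on this arc of $\Gamma$. The number is therefore $O(\sqrt\kappa)$ and must vanish. Summing around the ring proves the claim.

Parametrise a collar of unit width outside $\Gamma$ radially by $(\sigma,t)\in\Gamma\times[0,1]$. This map is bi-Lipschitz with absolute constants. Redefine the pair there by
$$
\psi=\big(1+(1-t)(\rho(\sigma)-1)\big)e^{i\vartheta(\sigma)},\qquad B=\big(\vartheta'(\sigma)-(1-t)v(\sigma)\big)\,d\sigma,
$$
and continue outwards with $t=1$. The result is admissible, has flux $2\pi d$, and has action $O(\kappa)$ outside $\Gamma$. It remains to take $r$ large. ∎

### A.2 One Vortex Costs Strictly Less than Several

The next lemma was suggested by the unwinding inequality that Murakami [Mur26] uses in degree one. We prove it by a max-flow min-cut argument.

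**Lemma A.2.** *Let $Z\subset\mathbb R^2$ be finite, and let $d:Z\to\mathbb Z$ satisfy $\sum d_z\ge1$. Suppose that $v,F\in L^1$ have compact support and that $\operatorname{curl}v+F=2\pi\sum d_z\delta_z$. Then there are $z\in Z$ and $(v',F')$ with*
$$
|v'|\le|v|,\qquad0\le F'\le F_+,\qquad\operatorname{curl}v'+F'=2\pi\delta_z .
$$

*Proof.* For compactly supported Lipschitz $u$ and for $I\subset Z$, let
$$
p(u)=\int\big(|v||\nabla u|+F_+u_+\big),\qquad\operatorname{cap}(I)=\inf\{p(u):u\ge0,\ u|_Z=\mathbf 1_I\}.
$$
Testing the equation gives $2\pi\sum_Id_z\le\operatorname{cap}(I)$. Using $(u-u')_+$ and $(u'-u)_+$ as competitors gives
$$
\operatorname{cap}(I\setminus J)+\operatorname{cap}(J\setminus I)\le\operatorname{cap}(I)+\operatorname{cap}(J).
$$
Suppose that $Z$ can be covered by sets of capacity less than $2\pi$. By the last inequality, such a cover of minimal total cardinality is a partition. Each part has total charge less than one, and hence at most zero. This contradicts $\sum d_z\ge1$.

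There is thus a $z$ with $\operatorname{cap}(I)\ge2\pi$ for every $I\ni z$. Slicing $u_+$ between its consecutive values on $Z$ gives $2\pi u(z)\le p(u)$ for all $u$. By the Hahn–Banach theorem, the functional $(\nabla u,u)\mapsto2\pi u(z)$ has a linear extension dominated by $(X,y)\mapsto\int(|v||X|+F_+y_+)$. Representing it by $L^1$–$L^\infty$ duality gives $(v',F')$. ∎

**Proposition A.3.** *For every $\lambda>0$, one has $\inf_{n\ge2}\mathsf S_n>\mathsf S_1$.*

*Proof.* Let $(A,\phi)$ be smooth and admissible, with $n\ge2$ and $\mathscr S<\mathsf S_1+1$. By Sard's theorem, we may assume that $\phi$ has finitely many zeros, all non-degenerate. With $\rho=|\phi|$ and $v=\nabla\arg\phi-A$,
$$
\mathscr S=\frac12\int\Big(F^2+\rho^2|v|^2+|\nabla\rho|^2+\frac\lambda4(\rho^2-1)^2\Big).
$$
Lemma A.2 applied to $(v,F)$ gives $(v',F')$ and a point $z'$. Applied to $(v-v',F-F')$, it gives $(v'',F'')$ and a point $z''$, with $|v''|\le2|v|$ and $F'+F''\le F_+$.

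Choose a continuous $A'$ with curl $F'$. Then $v'+A'=\nabla\arg(x-z')+\nabla\alpha$ for some function $\alpha$. The field $\phi'=\rho\,e^{i\alpha+i\arg(x-z')}$ is locally Lipschitz, because $\rho|v'|$ is bounded. The pair $(A',\phi')$ is admissible with flux $2\pi$, and therefore
$$
\mathscr S(A,\phi)\ge\mathscr S(A',\phi')+\tfrac12\|F''\|_{L^2}^2\ge\mathsf S_1+\tfrac12\|F''\|_{L^2}^2 .
$$

It remains to bound $\|F''\|_{L^2}$ from below. Consider circles of radius $r\ge1$ about $z''$. If such a circle meets $\{\rho<\frac12\}$, the action density integrates along it to at least $c$. These radii thus have bounded total measure. For almost every other $r\le\sqrt\pi/\|F''\|_{L^2}$, Stokes' theorem gives $\oint|v''|\ge\pi$, and so $\oint\rho^2|v''|^2\ge\pi/(8r)$. Since $\int\rho^2|v''|^2\le8(\mathsf S_1+1)$, integrating in $r$ gives $\|F''\|_{L^2}\ge c(\lambda)$. ∎

## Appendix B The Renormalised Model on a Fixed Torus

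Throughout this appendix $L$ is fixed, and constants may depend on $L$ and $\lambda$. As in [BFS81, BCCKM26], we integrate out the Higgs field first and control large gauge fields by the diamagnetic inequality. We use three standard facts.

- **Gaussian chaos** [LT91, Sec. 3.2]. A Banach space valued polynomial $X$ of degree at most $d$ in Gaussian variables satisfies $\mathbb P(\|X\|>t(\mathbb E\|X\|^2)^{1/2})\le C_de^{-c_dt^{2/d}}$.
- **The non-commutative Khintchine inequality** [LP86]. A centred Gaussian Hermitian matrix $X$ satisfies $(\mathbb E\|X\|_3^2)^{1/2}\lesssim\|(\mathbb EX^2)^{1/2}\|_3$.
- **The Kato–Seiler–Simon inequality** [Sim05, Thm. 4.1]. A function $f$ and a Fourier multiplier $g$ satisfy $\|fg\|_3\lesssim\|f\|_{L^3}\|g\|_3$. Its proof by interpolation applies on the lattice.

By duality, the last inequality gives, for any operator $X$ and Fourier multipliers $g_1,g_2$,
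$$
\|(g_1Xg_2)(x,x)\|_{L^3_x}\lesssim\|g_1\|_3\|X\|_3\|g_2\|_3. \tag{B.1}
$$

### B.1 Gauge Fixing and the Covariant Laplacian

Momenta lie in $\frac{2\pi}L\mathbb Z^2$ modulo $\frac{2\pi}a\mathbb Z^2$. We write $|k|$ for the distance to zero, and set
$$
\langle k\rangle=2+|k|,\qquad\hat k_j=\tfrac2a\sin\tfrac{ak_j}2,\qquad\omega(k)=1+|\hat k|^2,\qquad G=(1-\Delta)^{-1},\qquad\epsilon=\tfrac1{100}.
$$
Let $\mathsf P_N$ be the projection onto $|k|\le N$. We have $G(x,x)=c_a+O(1)$, $\|G^{1/2}\|_3\lesssim1$ and $\|G^{1/2}\|_1\lesssim a^{-1}$.

On $\{Q=0\}$, gauge-invariant quantities may be computed with $U=e^{iaA}$ and $A=\xi+\sqrt\hbar\,\mathsf a$. Here $\xi$ is uniform on $[-\frac\pi L,\frac\pi L]^2$, or on any fixed translate of this square. The field $\mathsf a$ is an independent divergence-free Gaussian field of spatial mean zero. Its coefficient along the mode $L^{-1}\mathsf e_j(k)e^{ik\cdot(x+ae_j/2)}$, where $\mathsf e(k)=\hat k^\perp/|\hat k|$, has variance $|\hat k|^{-2}$. Let $\mathbb P$ be the law of $A$. Set $\sigma_N=\mathbb E|\mathsf P_N\mathsf a(x)|^2\lesssim\log N$, so that $\sigma_\infty=c_a+O(1)$.

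For $s=(s_1,s_2)$ and $w=(w_1,w_2)$, define $K_1(s)=G^{1/2}J(s)G^{1/2}$ and $K_2(w)=G^{1/2}M(w)G^{1/2}$ through the forms
$$
\langle\phi,J(s)\phi\rangle=-2\sum_j\int s_j\operatorname{Im}(\bar\phi\nabla_j\phi),\qquad\langle\phi,M(w)\phi\rangle=\sum_j\int w_j\operatorname{Re}\big(\bar\phi\,\phi(\cdot+ae_j)\big).
$$
The Kato–Seiler–Simon inequality and the bound $\sum_p\omega(p)^{-1}\omega(p+k)^{-1}\lesssim\langle k\rangle^{-1}$ give
$$
\|K_1(s)\|_3\lesssim\|s\|_{L^3},\qquad\|K_2(w)\|_2\lesssim\|w\|_{H^{-1/2}}. \tag{B.2}
$$
Also $M(1,1)=2+\frac{a^2}2\Delta$, so $\|K_2(1,1)-2G\|_2\lesssim a$. If $s$ is divergence-free, then $\|J(s)\phi\|_{L^2}\lesssim\|s\|_\infty\|\nabla\phi\|_{L^2}$.

Expanding the square gives $-\Delta_A=-\Delta+J(a^{-1}\sin aA)+M(2a^{-2}(1-\cos aA))$. Hence, with $A^2=(A_1^2,A_2^2)$,
$$
G^{1/2}(1-\Delta_A)G^{1/2}=1+K_1(A)+K_2(A^2)+\operatorname{Err}(A). \tag{B.3}
$$
If $\|A\|_\infty\le a^{-\epsilon}$, Taylor's theorem gives $\|\operatorname{Err}(A)\|\lesssim a^{3/2}$ and $\|\operatorname{Err}(A)\|_1\lesssim a^{3/4}$.

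Define the vacuum polarisation and the associated energy constant by
$$
\mathscr P(A)=\operatorname{tr}K_2(A^2)-\tfrac12\operatorname{tr}K_1(A)^2,\qquad\mathfrak e_L=\mathbb E\mathscr P(\mathsf a)-c_a\operatorname{tr}G .
$$
Let $r(X)=\operatorname{tr}(\log(1+X)-X+\frac12X^2)$. Suppose that $X=K_1(A)+Y+\operatorname{Err}(A)$ with $Y=K_2(A^2)-\sigma G$, that $1+X>0$, and that $\|A\|_\infty\le a^{-\epsilon}$ and $\|X\|\lesssim a^{-1/4}$. Since $K_1$ is imaginary antisymmetric and $Y$ is real symmetric, $\operatorname{tr}K_1=\operatorname{tr}K_1Y=0$. Thus
$$
\log\det(1+X)=\mathscr P(A)-\sigma\operatorname{tr}G-\tfrac12\|Y\|_2^2+r(X)+O(a^{1/2}). \tag{B.4}
$$

For a polynomial $P$ on $\mathbb C=\mathbb R^2$, write ${:}P{:}_c=e^{-\hbar c\Delta_{\mathbb R^2}/2}P$. We omit the subscript when $c=c_a$. Let
$$
V(z)=\tfrac\lambda8(|z|^2-1)^2-\tfrac12|z|^2,\qquad\mathcal V(\phi)=\int{:}V(\phi){:}\,,\qquad H_A=1-\Delta_A-\hbar c_a .
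$$
Normalise $d\phi$ so that $\gamma_H(d\phi)=\det(H)\,e^{-\langle\phi,H\phi\rangle/2\hbar}d\phi$ is a probability measure for every $H>0$. Then $\mu_L(\,\cdot\mid Q=0)$ is the normalisation of
$$
\mathfrak m(dA,d\phi)=e^{\hbar\mathfrak e_L}\det(G^{-1})\exp\Big(-\frac{\langle\phi,H_A\phi\rangle}{2\hbar}-\frac{\mathcal V(\phi)}\hbar\Big)\,d\phi\,\mathbb P(dA).
$$
Under white noise, $\int F$ has density $(2\pi\hbar L^2)^{-1/2}$ at zero. By Section 1.2, the sector $Q=0$ therefore contributes
$$
\mathrm{const}^{L^2}\Big(\frac{2\pi}{\hbar L^2}\Big)^{1/2}e^{-\hbar\mathfrak e_L}\det(G)\;\mathfrak m(1) \tag{B.5}
$$
to the partition function. Here and below, "const" may depend on $a$ and $\hbar$ but not on $L$.

### B.2 The Vacuum Polarisation

The constant $\mathfrak e_L$ diverges as $a\to0$. The bootstrap requires this divergence to be proportional to the volume.

**Lemma B.1.** *On divergence-free fields, $\mathscr P$ is diagonal in momentum, with symbol $|\Pi_L(k)|\lesssim\log\langle k\rangle$. Moreover, $\mathfrak e_L=L^2\mathfrak e(a)+O(1)$, where $\mathfrak e(a)$ does not depend on $L$.*

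*Proof.* A Fourier computation gives $\Pi_L(k)=t_L-L^{-2}\sum_p\beta(p,k)$, where
$$
t_L=G(x,x+ae_1)=\big(1+\tfrac{a^2}4\big)G(x,x)-\tfrac14,\qquad\beta(p,k)=\frac{\big(\mathsf e(k)\cdot\nabla\omega(p+k/2)\big)^2}{2\,\omega(p)\,\omega(p+k)} .
$$
For $k=0$, $\mathsf e$ is any unit vector. Since $\mathsf e(k)\cdot\hat k=0$, the numerator is at most $4\min(|\hat p|,|\widehat{p+k}|)^2$. Hence
$$
\beta\lesssim(\langle p\rangle+\langle k\rangle)^{-2},\qquad|\partial\beta|\lesssim(\langle p\rangle+\langle k\rangle)^{-2}\big(\langle p\rangle^{-1}+\langle p+k\rangle^{-1}\big), \tag{B.6}
$$
where $\partial$ is a derivative in $p$, or in $k$ at fixed $\mathsf e$. The second bound integrates in $p$ to $O(\langle k\rangle^{-1})$.

Let $\Pi_\infty$ and $G_\infty$ be defined with integrals in place of sums over $p$. Let $d_L=G(x,x)-G_\infty(x,x)=O(1)$. Comparing Riemann sums with integrals gives
$$
\Pi_L(k)=\Pi_\infty(k)+\big(1+\tfrac{a^2}4\big)d_L+O(\langle k\rangle^{-1}). \tag{B.7}
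$$

Integration by parts in $t_\infty=\int\frac{\partial_1^2\omega}{2\omega}\frac{dp}{4\pi^2}$ gives the Ward identity
$$
\Pi_\infty(k)=\mathsf e(k)\cdot(\mathbf b(0)-\mathbf b(k))\,\mathsf e(k),\qquad\mathbf b(k)=\int\frac{\nabla\omega(p)\otimes\nabla\omega(p)}{2\,\omega(p-k/2)\,\omega(p+k/2)}\frac{dp}{4\pi^2}.
$$
The region $|p|\le\langle k\rangle$ contributes $O(\log\langle k\rangle)$ to each term. On its complement, the two integrands differ by $O(|k||p|^{-3})$. Thus $|\mathbf b(0)-\mathbf b(k)|\lesssim\log\langle k\rangle$, which proves the first claim.

Using $|\nabla\mathsf e|\lesssim|k|^{-1}$ and (B.6), we also obtain $|\nabla\Pi_\infty(k)|\lesssim|k|^{-1}\log\langle k\rangle$. The gradient of $\Pi_\infty/|\hat k|^2$ is therefore integrable away from zero, uniformly in $a$. Inserting (B.7) into $\mathbb E\mathscr P(\mathsf a)=\sum_{k\ne0}\Pi_L(k)/|\hat k|^2$ gives
$$
\mathfrak e_L=L^2\Big(\int_{|k|>1}\frac{\Pi_\infty(k)}{|\hat k|^2}\frac{dk}{4\pi^2}-c_aG_\infty(x,x)\Big)+L^2d_L\Big(\big(1+\tfrac{a^2}4\big)\sigma_\infty-c_a\Big)+O(1).
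$$
The second term is bounded. ∎

### B.3 Stability and the LDP Upper Bound

For dyadic $N\le1/a$, set
$$
B=\mathsf P_NA,\qquad\psi=\mathsf P_N\phi,\qquad w^\circ=A^2-B^2-\tfrac\hbar2(\sigma_\infty-\sigma_N)(1,1).
$$
Let $\Omega_N$ be the event that $\|B\|_\infty\le N^\epsilon$, $\|A\|_\infty\le a^{-\epsilon}$, and
$$
\|K_1(A-B)\|_3+\|w^\circ\|_{H^{-1/2}}+|\mathscr P(A-B)-\mathbb E\mathscr P(A-B)|\le N^{-1/5}.
$$
With $m_N=\sigma_N+c_a-\sigma_\infty=O(\log N)$, put
$$
H=H_A+\hbar m_N,\qquad H_0=1-\Delta_B,\qquad\mathcal V_N=\mathcal V-\tfrac12\hbar m_N\int{:}|\phi|^2{:}\,.
$$

**Lemma B.2.** *For large $N$, one has $\mathbb P(\Omega_N^c)\le Ce^{-cN^\epsilon/\hbar}$. On $\Omega_N$:*

*(a) $H\ge cN^{-2\epsilon}G^{-1}$ and $\|G^{1/2}HG^{1/2}-1\|_3\lesssim N^{2\epsilon}$;*

*(b) $\langle\phi,H\phi\rangle\ge(1-CN^{-1/10})\langle\psi,H_0\psi\rangle$ for every $\phi$;*

*(c) $\mathfrak m(dA,d\phi)=D_N(A)\,e^{-\mathcal V_N(\phi)/\hbar}\,\gamma_H(d\phi)\,\mathbb P(dA)$, with $e^{-CN}\le D_N\le e^{C\log^2N}$.*

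*Proof.* Let $\mathsf a_>=(1-\mathsf P_N)\mathsf a$. By translation invariance, $\mathbb EK_1(\mathsf a_>)^2$ is a Fourier multiplier. By (B.6), its symbol is
$$
2L^{-2}\sum_{|k|>N}\frac{\beta(p,k)}{|\hat k|^2}\lesssim N^{-1/2}\langle p\rangle^{-3/2}.
$$
The Khintchine inequality gives $\mathbb E\|K_1(\mathsf a_>)\|_3^2\lesssim N^{-1/2}$.

The field $w^\circ$ is $\sqrt\hbar$ times a first chaos plus $\hbar$ times a second chaos. Their mean squared $H^{-1/2}$-norms are bounded by $\sum_{|k|>N}|k|^{-3}\log|k|\lesssim N^{-1/2}$. By Lemma B.1, the variance of $\mathscr P(\mathsf a_>)$ obeys the same bound. Finally, $\mathbb E\|\mathsf P_N\mathsf a\|_\infty^2\lesssim\log^2N$ and $\mathbb E\|\mathsf a\|_\infty^2\lesssim\log^2a$. The chaos tail bound now gives the probability estimate.

Let $X=G^{1/2}HG^{1/2}-1$ and $X_0=G^{1/2}H_0G^{1/2}-1$. On $\Omega_N$, (B.2) and (B.3) give
$$
\|X_0\|_3\lesssim N^{2\epsilon},\qquad\|X-X_0\|_3\lesssim N^{-1/5}.
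$$
Moreover, $\|\nabla\phi\|_{L^2}\lesssim\|\nabla_B\phi\|_{L^2}+N^\epsilon\|\phi\|_{L^2}$, so $1+X_0\ge cN^{-2\epsilon}$. This proves (a), as well as $H\ge(1-CN^{-1/10})H_0$. Since $B$ is divergence-free, $\|(1-\mathsf P_N)X_0\|\lesssim N^{2\epsilon-1}$. The off-diagonal blocks of $1+X_0$ are thus small relative to its lower bound, and (b) follows.

For (c), apply (B.4) to $X$ and $X_0$. The terms $\|Y\|_2^2$ differ by $O(N^{2\epsilon-1/5})$. Along the segment $X_t$ from $X_0$ to $X$,
$$
\Big|\frac d{dt}r(X_t)\Big|=\big|\operatorname{tr}\big((X-X_0)X_t^2(1+X_t)^{-1}\big)\big|\lesssim N^{6\epsilon-1/5}.
$$
Also $\mathscr P(A)=\mathscr P(B)+\mathscr P(A-B)$ and $|\mathbb E\mathscr P(\mathsf P_N\mathsf a)|\lesssim\log^2N$. Therefore
$$
\log\det(1+X)=\log\det(1+X_0)+\hbar\mathfrak e_L+\hbar m_N\operatorname{tr}G+O(\log^2N).
$$
By definition, $\log D_N=\hbar\mathfrak e_L+\hbar m_Nc_aL^2-\log\det(1+X)$. Hence $\log D_N=-\log\det(1+X_0)+O(\log^2N)$. Finally, $\log\det(1+X_0)$ is non-negative by the diamagnetic inequality, and at most $CN$ by (B.4). ∎

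The next lemma is Nelson's argument [Nel66] for the measure $\gamma_H$. For dyadic $n\ge N$, put
$$
c^{(n)}(x)=c_a-(H^{-1}-\mathsf P_nH^{-1}\mathsf P_n)(x,x).
$$

**Lemma B.3.** *Let $N$ be large and $A\in\Omega_N$. Then $\|c^{(n)}\|_{L^3}\lesssim\log n$, and every monomial $P$ of degree at most four satisfies*
$$
\gamma_H\Big(\Big|\int{:}P(\phi){:}-\int{:}P(\mathsf P_n\phi){:}_{c^{(n)}}\Big|>n^{-1/5}\Big)\le Ce^{-cn^\epsilon/\hbar}. \tag{B.8}
$$
*Moreover, $\gamma_H(e^{-2\mathcal V_N/\hbar})\le e^{C\log^2N/\hbar}$ and $\mathfrak m(\Omega_N^c)\le e^{-cN^\epsilon/\hbar}$.*

*Proof.* By Lemma B.2 (a), $H^{-1}-G=G^{1/2}X'G^{1/2}$ with $\|X'\|_3\lesssim N^{4\epsilon}$. By (B.1), the function $\varsigma(x)=H^{-1}(x,x)-c_a$ has $L^3$-norm $O(N^{4\epsilon})$. Since $\|(1-\mathsf P_n)G^{1/2}\|_3\lesssim n^{-1/3}$, (B.1) also gives the bound on $c^{(n)}$.

Reorder both terms in (B.8) with respect to their true variances under $\gamma_H$. In both cases, the Wick constant changes by $\varsigma$. The difference is then a sum of homogeneous chaoses
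$$
\hbar^j\int\varsigma^j\big(P_d(\phi)-P_d(\mathsf P_n\phi)\big),
$$
Wick ordered with respect to $\gamma_H$, where $P_d$ is a monomial of degree $1\le d\le4$ and $j\le1$.

The variance of such a chaos is monotone in the covariance, and $H^{-1}\lesssim N^{2\epsilon}G$. For the covariance $G$, the variance is bounded by a constant times
$$
\|\varsigma^j\|_{L^2}^2\ \sup_k\sum_{|p|>n}\langle p\rangle^{-2}\langle k-p\rangle^{-3/2}\lesssim\|\varsigma^j\|_{L^2}^2\,n^{-1}.
$$
Each chaos therefore has standard deviation $O(\hbar^{d/2}N^{8\epsilon}n^{-1/2})$, which proves (B.8).

Completing the square shows that the level-$n$ approximation of $\mathcal V_N$ is at least $-C\int(1+|c^{(n)}|+|m_N|)^2\ge-C\log^2n$. Thus $\gamma_H(\mathcal V_N<-C\log^2n)\le Ce^{-cn^\epsilon/\hbar}$. Summing over dyadic $n\ge N$ gives the exponential moment.

By Lemma B.2, it follows that $\mathfrak m(\Omega_{2n}\setminus\Omega_n)\le e^{(C\log^2n-cn^\epsilon)/\hbar}$. Let $n_*$ be the largest dyadic integer not exceeding $1/a$. For every $A$, the density of the $A$-marginal of $\mathfrak m$ is at most $e^{C\log^2a/\hbar}$. This follows from the pointwise lower bound on the potential, the diamagnetic inequality, and $|\mathfrak e_L|\lesssim\log^2a$. It gives the same estimate for $\mathfrak m(\Omega_{n_*}^c)$. Summing over dyadic $n$ from $N$ to $n_*$ finishes the proof. ∎

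We identify $B$ and $\psi$ with the continuum trigonometric polynomials that have the same coefficients. For fixed $N$, lattice and continuum quantities agree up to $o(1)$, uniformly on bounded sets.

**Lemma B.4.** *Given $s,\tau>0$, let $N$ be sufficiently large and then $\hbar$ small. There is an event $\mathcal G\subset\Omega_N$ for which Proposition 4.2 holds with $\mathfrak m$ in place of $\mu_l$. In addition, $|\int{:}P(\phi){:}-\int P(\psi)|\le\tau$ on $\mathcal G$ for all monomials $P$ of degree at most four.*

*Proof.* Let $\mathcal G$ be the subset of $\Omega_N$ on which:

- $\|\psi\|_\infty\le N$, and the differences in (B.8) with $n=N$ are at most $N^{-1/5}$;
- $|(A-B)([z,z'])|\le N^{-1/4}$ and $\|(A-B)(\ell_{z,\cdot})\|_{L^2(\square_z)}\le N^{-1/4}$ for all $z,z'$;
- $|\phi_z-\psi_z|\le N^{-1/5}$ for all $z$, with both terms computed on the lattice.

The integral of $A-B$ along an axis-parallel segment has variance $O(\hbar\sum_{|k|>N}|k|^{-2}\langle k_1\rangle^{-2})=O(\hbar/N)$. Given an $A$ satisfying the second condition, $\phi_z-\psi_z$ is Gaussian with variance $O(\hbar N^{2\epsilon-1/2})$. Also $\gamma_H(\|\psi\|_\infty^2)\lesssim\hbar N^{2\epsilon}\log^2N$. Hence $\Omega_N\setminus\mathcal G$ has probability at most $Ce^{-cN^\epsilon/\hbar}$ under $\gamma_H(d\phi)\mathbb P(dA)$. Lemma B.3 and the Cauchy–Schwarz inequality give $\mathfrak m(\mathcal G^c)\le e^{-cN^\epsilon/\hbar}$, which is (a).

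Claim (c) holds by definition. So does the claim about monomials, because the remaining Wick corrections are $O_N(\hbar)$.

For (b), let $\mathfrak q=\frac12(\|\operatorname{curl}B\|_{L^2}^2+\langle\psi,H_0\psi\rangle)$ and $\kappa=CN^{-1/10}$. The two quadratic forms in $\mathfrak q$ have rank $O(N^2)$. For $C$ large, Lemma B.2 (b) therefore gives
$$
\mathbb E\big[\mathbf 1_{\Omega_N}\gamma_H(e^{(1-\kappa)\mathfrak q/\hbar})\big]\le C_N .
$$
On $\mathcal G$, we have $\mathscr S(B,\psi)=\mathfrak q+\int V(\psi)+o(1)$, and $\int V(\psi)\ge-C$. If $\mathscr S(B,\psi)\ge t$, it follows that
$$
-\mathcal V_N\le(1-\kappa)\mathfrak q-(1-\kappa)t+C\kappa+o(1).
$$
Inserting this into Lemma B.2 (c) proves (b). ∎

### B.4 Laplace Asymptotics

We localise with Lemma B.4, and obtain uniform integrability from the Gaussian tails of a homogeneous norm of the noise. This scheme follows [BA88, FK22].

*Proof of Propositions 2.2 and 4.2.* **Step 1: Localisation.** Write $A=\sqrt\hbar\,\mathsf A$, so that $\mathsf A=\zeta+\mathsf a$ with $\zeta=\xi/\sqrt\hbar$. Let $\mathsf w=\mathsf A^2-\frac12\sigma_\infty(1,1)$ and
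$$
\mathcal N_1=1+|\zeta|+\|K_1(\mathsf A)\|_3+\|\mathsf w\|_{H^{-1/2}}^{1/2}+|\mathscr P(\mathsf A)-\mathbb E\mathscr P(\mathsf a)|^{1/2}.
$$
Fix a small $\kappa>0$, and let $\phi_0$ be the spatial mean of $\phi$. Define two events:

- $\mathcal S_1$: $\sqrt\hbar\,\mathcal N_1\le\kappa$ and $\|A\|_\infty\le a^{-\epsilon}$;
- $\mathcal S_2$: $||\phi_0|-1|\le\kappa$, and $|L^{-2}\int{:}\phi^i\bar\phi^j{:}-\phi_0^i\bar\phi_0^j|\le\kappa$ for $i+j\le4$.

In our gauge, $\mathscr S(B,\psi)\to0$ forces $B\to0$ in $H^1$, and forces $\psi$ to approach the unimodular constants in $H^1$. Indeed, any weak limit is flat and has a non-vanishing parallel section, so its constant part $\xi$ is zero. By (B.2) and Lemma B.1, there is thus a $t>0$, independent of $N$, such that
$$
\mathcal G\cap\{\mathscr S(B,\psi)\le t\}\subset\mathcal S:=\mathcal S_1\cap\mathcal S_2
$$
for large $N$ and small $\hbar$. Lemma B.4 gives $\mathfrak m(\mathcal S^c)\le e^{-c/\hbar}$.

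**Step 2: Fixing the global phase.** Consider the function
$$
\Psi=|\phi_0|\exp\big(-L^2(\operatorname{Im}\phi_0)^2/2\hbar\big)\mathbf 1_{|\arg\phi_0|\le\kappa}.
$$
Its average over global phase rotations is $(1+o(1))(\hbar/2\pi L^2)^{1/2}$, uniformly on $\mathcal S$. For every gauge-invariant event $E$, we obtain
$$
\mathfrak m(E\cap\mathcal S)=(1+o(1))(2\pi L^2/\hbar)^{1/2}\,\mathfrak m(\Psi\mathbf 1_{E\cap\mathcal S}). \tag{B.9}
$$

**Step 3: Expansion.** Let $X=G^{1/2}H_AG^{1/2}-1$. On $\mathcal S_1$, (B.2)–(B.4) and $a\le\hbar$ give
$$
\|X\|_3+|\log\det(1+X)-\hbar\mathfrak e_L|\lesssim\sqrt\hbar\,\mathcal N_1 .
$$
Since $J(A)1=0$, we also have $H_A1=1+\hbar y$, where $\|y\|_{H^{-1}}\lesssim\mathcal N_1^2$ and $\int y=\int(|\mathsf A|^2-c_a)+O(\sqrt\hbar)$.

Write $\phi=1+\sqrt\hbar\,\eta$ with $\eta=\eta_1+i\eta_2$. Define a probability measure $\nu$ as follows. The field $\mathsf a$ has its usual law, and $\zeta$ is an independent centred Gaussian vector with covariance $L^{-2}$. Given these, $\sqrt\hbar\,\eta$ has law $\gamma_{H_A}$ on $\mathcal S_1$, and $\gamma_{G^{-1}}$ otherwise. Expanding the action in (B.9) gives
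$$
\mathfrak m(E\cap\mathcal S)=(1+o(1))\Big(\frac{\hbar L^2}{2\pi}\Big)^{1/2}\nu\big(\mathbf 1_{E\cap\mathcal S'}|\phi_0|\,e^{-\mathcal Q-\mathcal R}\big), \tag{B.10}
$$
where $\mathcal S'=\mathcal S\cap\{|\arg\phi_0|\le\kappa\}$ and
$$
\mathcal Q=\tfrac12\int(|\mathsf a|^2-c_a)+\tfrac12\langle\eta,W\eta\rangle-\tfrac12(\lambda-2)c_aL^2,\qquad\langle\eta,W\eta\rangle=\int(\lambda\eta_1^2-|\eta|^2)+L^{-2}\Big(\int\eta_2\Big)^2.
$$
With $\mathcal N_2=|\int{:}\eta_1|\eta|^2{:}|^{1/3}+|\int{:}|\eta|^4{:}|^{1/4}$, where each component of $\eta$ is Wick ordered with constant $c_a$, the remainder satisfies
$$
|\mathcal R|\lesssim\sqrt\hbar\,\mathcal N_1+\sqrt\hbar\,|\langle y,\eta\rangle|+\sqrt\hbar\,\mathcal N_2^3+\hbar\,\mathcal N_2^4 .
$$

**Step 4: Uniform integrability.** By the moment bounds in Lemmas B.2 and B.3, $\mathcal N_1$ and $\mathcal N_2$ have Gaussian tails under $\nu$, uniformly in $\hbar$ and in small $\kappa$. The same bounds give $\nu(\mathcal S')\to1$, and $\mathcal R\to0$ in probability.

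On $\mathcal S'$ we have $\sqrt\hbar\,\mathcal N_2\lesssim\kappa^{1/4}$, so the last two terms in the bound on $\mathcal R$ are $O(\kappa^{1/4}\mathcal N_2^2)$. Given $A\in\mathcal S_1$, the variable $\sqrt\hbar\langle y,\eta\rangle$ is Gaussian with variance $O(\kappa^2\mathcal N_1^2)$. Any prescribed moment of $\mathbf 1_{\mathcal S'}e^{|\mathcal R|}$ is therefore bounded if $\kappa$ is small.

The real operator $G^{-1}+W$ has symbol $\lambda+|\hat k|^2$ on $\eta_1$ and $|\hat k|^2+\mathbf 1_{k=0}$ on $\eta_2$. Hence there is $p_0>1$ such that $H_A+pW\ge cG^{-1}$ on $\mathcal S_1$, for $1\le p\le p_0$ and small $\kappa$. The conditional mean of $\exp(-\frac p2(\langle\eta,W\eta\rangle-\operatorname{tr}WG))$ is
$$
{\det}_2(1+pWH_A^{-1})^{-1/2}\exp\big(-\tfrac p2\operatorname{tr}W(H_A^{-1}-G)\big),
$$
with real traces and the Carleman–Fredholm determinant $\det_2$. We have $\|H_A^{-1}-G\|_1\lesssim\|X\|_3$, $\|G\|_2\lesssim1$ and $\operatorname{tr}WG=(\lambda-2)c_aL^2+O(1)$. The conditional mean is therefore bounded, and differs from its value at $X=0$ by $O(\|X\|_3)$. The factor $e^{-\frac12\int(|\mathsf a|^2-c_a)}$ has bounded moments of all orders.

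It follows that the integrand in (B.10) is bounded in $L^p(\nu)$ for some $p>1$. For $E$ the whole space, its mean is $\Theta_L+o(1)$, where $\Theta_L$ is the mean of $e^{-\mathcal Q}$ with $H_A$ replaced by $G^{-1}$. Jensen's inequality gives $\Theta_L\ge c$.

**Step 5: Evaluation.** With primes denoting omission of the zero mode,
$$
\Theta_L=\mathrm{const}^{L^2}\,\frac{\det'(-\Delta)^{1/2}}{\det(1-\Delta)^{1/2}}\cdot\frac{\det(1-\Delta)}{\det(\lambda-\Delta)^{1/2}\det'(-\Delta)^{1/2}} .
$$
Insert $\mathfrak m(1)=(1+o(1))(\hbar L^2/2\pi)^{1/2}\Theta_L$ into (B.5). The prefactors and the massless determinants cancel. Lemma B.1 and $\mu_L(Q\ne0)\to0$ now give Proposition 2.2. Since $\mathfrak m(1)$ is of order $\sqrt\hbar$, Lemma B.4 gives Proposition 4.2. ∎

Hölder's inequality in (B.10) also shows that, for gauge-invariant events,
$$
\nu(E)\to0\quad\Longrightarrow\quad\mu_L(E)\to0. \tag{B.11}
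$$

### B.5 Creation of a Vortex Pair

*Proof of Proposition 4.3.* **Step 1: A trial measure.** Take a smooth admissible pair with flux $2\pi n$ and action less than $\mathsf S_n+\tau/4$. Let $R$ be so large that its action density is supported in a disc of radius $R/4$, and set $L=2R$. Place the pair at the centre of $\Sigma_1$, and its conjugate at the centre of $\Sigma_2$.

The total degree is zero, so this defines a smooth periodic pair $(A^\star,\phi^\star)$, which we put in Coulomb gauge. Discretise $A^\star$ by averaging over edges, and remove the lattice divergence by a lattice gauge transformation. We keep the same notation for the result. It converges to the continuum pair, with bounded difference quotients of every order. Outside the two discs, $\phi^\star$ is unimodular and exactly parallel. We centre the range of $\xi$ at the mean of $A^\star$.

Sample $A$ from $\nu$ and set $A'=A+A^\star$. For a large fixed $N$, we have $A\in\mathcal S_1$ and $A'\in\Omega_N$ with probability tending to one. We restrict to this event. Let $H'=H_{A'}+\hbar m_N$ and $\phi'=\phi^\star+\sqrt\hbar\,\eta'$, where $\sqrt\hbar\,\eta'$ has law $\gamma_{H'}$. Call the resulting law $\nu'$.

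By (B.2) and (B.3), $G^{1/2}(H'-1+\Delta_{A^\star})G^{1/2}\to0$ in norm, in probability. By the chaos bounds of Lemma B.3, $\mathcal V_N(\phi')\to\int V(\phi^\star)$. Apply Lemma B.2 (c) and the Cameron–Martin formula for the two shifts. The linear terms in the exponent are of order $\hbar^{-1/2}$, so
$$
-\hbar\log\frac{d\mathfrak m}{d\nu'}\longrightarrow\mathscr S(A^\star,\phi^\star)<2\mathsf S_n+\frac\tau2\qquad\text{in }\nu'\text{-probability}. \tag{B.12}
$$
The two flux conditions hold with $\nu'$-probability tending to one. It therefore suffices to show that $\liminf\nu'(E)>0$. By (B.11), we know that $\liminf\nu(E)>0$.

**Step 2: Comparing the boundary laws.** Let $\Gamma$ be the union of the block boundaries. Apply to $(A',\phi')$ a lattice gauge transformation that equals $\overline{\phi^\star}$ outside the discs. There, the link variables become $e^{iaA}$ and the mean of the Higgs field becomes $1$. The operator $H'$ becomes an operator $H''$ that agrees with $H_A+\hbar m_N$ outside the discs.

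Given $A$, the two fluctuation fields on $\Gamma$ are centred Gaussians. Their precision operators are defined by
$$
\langle f,Mf\rangle=\min_{h|_\Gamma=f}\langle h,H_Ah\rangle,\qquad\langle f,M''f\rangle=\min_{h|_\Gamma=f}\langle h,H''h\rangle .
$$
Let $h=\mathcal Pf$ be the first minimiser. Choose a fixed Lipschitz function $0\le\varphi\le1$ that vanishes on $\Gamma$ and equals one near the discs. Since $H_Ah=0$ off $\Gamma$,
$$
\langle(1-\varphi)h,H_A(1-\varphi)h\rangle=\langle h,H_Ah\rangle+\langle\varphi h,H_A\varphi h\rangle .
$$
For the same reason, $\langle\varphi^2h,H_Ah\rangle=0$. Expanding the covariant differences then gives
$$
\langle\varphi h,H_A\varphi h\rangle=\sum_j\int(\nabla_j\varphi)^2\operatorname{Re}\big(\bar h\,\overline{U_j}\,h(\cdot+ae_j)\big)\le C\|h\|_{L^2}^2 .
$$
Using $(1-\varphi)h$ as a competitor for $M''$, we obtain $M''\le M+C\mathcal P^*\mathcal P$.

The operator $\mathcal PM^{-1}\mathcal P^*$ is the covariance of the conditional mean of the field given its values on $\Gamma$. It is thus bounded by $H_A^{-1}$, which has bounded Hilbert–Schmidt norm. The eigenvalues $r_i$ of $M^{-1}M''$ therefore satisfy $\sum(r_i-1)_+^2\le C$. Exchanging the two operators gives $\sum(r_i^{-1}-1)_+^2\le C$.

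Consequently, the relative entropy $\sum(r_i-1-\log r_i)$ of the two boundary laws is bounded. The entropy inequality gives
$$
\nu'(E\mid A)\ge\exp\big(-C/\nu(E\mid A)\big).
$$
Hence $\liminf\nu'(E)>0$. The claim follows from (B.12) and $\mathfrak m(1)\lesssim1$. ∎

## References

- [BA88] G. Ben Arous. Méthodes de Laplace et de la phase stationnaire sur l'espace de Wiener. *Stochastics* 25 (1988).
- [BBIJ84] T. Balaban, D. Brydges, J. Imbrie, A. Jaffe. The mass gap for Higgs models on a unit lattice. *Ann. Physics* 158 (1984).
- [BC24] B. Bringmann, S. Cao. Global well-posedness of the stochastic Abelian-Higgs equations in two dimensions. arXiv:2403.16878.
- [BCCKM26] N. Barashkov, A. Chandra, I. Chevyrev, A. Koller, A. Mohamed. A variational approach for the 2D Abelian Yang–Mills–Higgs measure. arXiv:2609.21972.
- [BCHZ26] B. Bringmann, S. Cao, M. Hairer, W. Zhao. Construction of the 2D non-Abelian Yang–Mills–Higgs measure via stochastic quantisation. arXiv:2611.03640.
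- [BFS79] D. Brydges, J. Fröhlich, E. Seiler. On the construction of quantized gauge fields. I. General results. *Ann. Physics* 121 (1979).
- [BFS81] D. Brydges, J. Fröhlich, E. Seiler. On the construction of quantized gauge fields. III. The two-dimensional abelian Higgs model without cutoffs. *Comm. Math. Phys.* 79 (1981).
- [BIJ88] T. Balaban, J. Imbrie, A. Jaffe. Effective action and cluster properties of the abelian Higgs model. *Comm. Math. Phys.* 114 (1988).
- [CDG77] C. Callan, R. Dashen, D. Gross. A mechanism for quark confinement. *Phys. Lett. B* 66 (1977).
- [Col85] S. Coleman. *Aspects of Symmetry.* Cambridge University Press, 1985.
- [FILS78] J. Fröhlich, R. Israel, E. Lieb, B. Simon. Phase transitions and reflection positivity. I. *Comm. Math. Phys.* 62 (1978).
- [FK22] P. Friz, T. Klose. Precise Laplace asymptotics for singular stochastic PDEs: the case of 2D gPAM. *J. Funct. Anal.* 283 (2022).
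- [Gro26] T. Grover. Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states. arXiv:2611.07400.
- [IN79] R. Israel, C. Nappi. Quark confinement in the two-dimensional lattice Higgs–Villain model. *Comm. Math. Phys.* 64 (1979).
- [JT80] A. Jaffe, C. Taubes. *Vortices and Monopoles.* Birkhäuser, 1980.
- [Kin86] C. King. The U(1) Higgs model. I, II. *Comm. Math. Phys.* 102 and 103 (1986).
- [KM24] T. Klose, A. Mayorcas. Large deviations of the $\Phi^4_3$ measure via stochastic quantisation. arXiv:2402.00975.
- [LN06] T. Lévy, J. Norris. Large deviations for the Yang–Mills measure on a compact surface. *Comm. Math. Phys.* 261 (2006).
- [LP86] F. Lust-Piquard. Inégalités de Khintchine dans $C_p$ $(1<p<\infty)$. *C. R. Acad. Sci. Paris* 303 (1986).
- [LT91] M. Ledoux, M. Talagrand. *Probability in Banach Spaces.* Springer, 1991.
- [Mur26] K. Murakami. Uniqueness and axial symmetry of degree-one minimizers for the magnetic Ginzburg–Landau energy. arXiv:2612.37158.
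- [Nel66] E. Nelson. A quartic interaction in two dimensions. In *Mathematical Theory of Elementary Particles*, MIT Press, 1966.
- [Ope26] OpenAI. The periodic spin-one Haldane gap. Preprint, github.com/openai/math, 2026.
- [Sim05] B. Simon. *Trace Ideals and Their Applications.* Second edition, American Mathematical Society, 2005.
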